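\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CFK}{\mathcal{CFK}}
\newcommand{\CFL}{\mathcal{CFL}}
\newcommand{\Hred}{\mathcal{HFK}_{\mathrm{red}}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\wt}{\widetilde}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}

\begin{document}

\title{Localization and the full knot Floer complex of periodic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\wt K$ be a knot of prime period $p$ with quotient knot $K$. We show that the completed Tate construction on the knot Floer complex of $\wt K$ over $\F_p[U,V]$ is a sum of $p$ Frobenius-twisted copies of the knot Floer complex of $K$. We prove a companion statement for the link formed by the knot and its axis. This extends Hendricks's localization theorems from the hat theories at $p=2$ to the full complexes at every prime. As a consequence, if the period $q$ is a power of $p$, then the reduced Floer homology over $\F_p$ of a large surgery on $\wt K$ is at least $q^2$ times as large as that of a large surgery on $K$. The constant $q^2$ is optimal. In particular, over $\F_p$ the quotient of a $q$-periodic L-space knot is an L-space knot.
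\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A knot $\wt K\subset S^3$ has \emph{period $q$} if it is carried to itself by a rotation $\tau$ of order $q$ about an unknotted axis $\wt J$ that misses it. The image of $\wt L=\wt K\cup\wt J$ in the orbit space is a link $L=K\cup J$ in $S^3$, and $K$ is the \emph{quotient knot}. The linking number $\lambda=\operatorname{lk}(K,J)=\operatorname{lk}(\wt K,\wt J)$ is prime to $q$.

Knot Floer homology is due to Ozsv\'ath and Szab\'o \cite{OS04} and to Rasmussen \cite{Ras}, and was extended to links in \cite{OS08}. For $q=2$, Hendricks \cite[Theorems 1.2 and 1.3]{Hen} constructed spectral sequences from $\widehat{\mathit{HFL}}(\wt L)$ to $\widehat{\mathit{HFL}}(L)$ and from $\widehat{\HFK}(\wt K)$ to $\widehat{\HFK}(K)$, each group being tensored with auxiliary vector spaces. Hendricks, Lipshitz and Sarkar \cite[Theorem 1.16]{HLS} reduced the auxiliary factors, and Boyle \cite{Boy} derived rank inequalities from their result. Bates and Parikh \cite{BP} treat free periods of order two. In all of these results, holomorphic disks are forbidden to cross the basepoints on the knot.

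Here we prove localization theorems for the complexes in which every basepoint may be crossed, and we do so at every prime. Fix a prime $p$, and put $\F=\F_p$ and $G=\Z/p$. Let $\CFK(K)$ be the knot Floer complex over $\F[U,V]$, which is equivalent to $\mathit{CFK}^\infty(K)$ with its two filtrations. Let $\CFK(K,s)$ be its summand in Alexander grading $s$.

For a complex $F$ with a $G$-action, $T(F)$ denotes the $\Z/2$-graded complex computing its Tate cohomology (Section \ref{sec:tate}). The space $\Lambda=T(\F)$ is two-dimensional and plays the part of $\Z_2((\theta))$ in \cite{Hen}. There is a spectral sequence from $H_*(F)\otimes\Lambda$ to $H_*(T(F))$. Let $X$ be a variable of Alexander grading $-p$, and set
\[
Y=XV^p,\qquad \mathcal R=\F[X,V]\otimes_{\F[Y]}\F[[Y]],\qquad
\sigma_j=\frac{(p-1)(\lambda-1)}2-j\lambda .
\]
The symbol $\simeq$ denotes a zigzag of quasi-isomorphisms respecting module structures and Alexander gradings.

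\begin{theorem}\label{thm:knot}
Let $\wt K$ have prime period $p$. There is a complex $F$ of $\F[X,V]$-modules with a linear $G$-action such that $F\simeq\CFK(\wt K)$, with $X$ acting as $U^p$, and
\[
T(F)\otimes_{\F[Y]}\F[[Y]]\ \simeq\ \bigoplus_{j=0}^{p-1}\bigl(\CFK(K)\otimes_{\phi_j}\mathcal R\bigr)\otimes\Lambda
\]
over $\mathcal R$. Here $\phi_j(V)=V^p$ and $\phi_j(U)=\gamma_jX$ for a unit $\gamma_j\in\F[[Y]]$. In the $j$th summand, a generator of $\CFK(K)$ of Alexander grading $s$ has Alexander grading $ps+\sigma_j$.
\end{theorem}

For links, let $\CFL(L)$ be the complex over $\F[U,V,U',V']$, where the primed variables belong to the axis. Put $Y'=U'V'$ and $\mathcal R'=\F[X,V,U',V']\otimes_{\F[Y,Y']}\F[[Y,Y']]$.

\begin{theorem}\label{thm:link}
Let $\wt K$ have prime period $p$. There is a complex $F$ of $\F[X,V,U',V']$-modules with a linear $G$-action such that $F\simeq\CFL(\wt L)$, with $X$ acting as $U^p$, and
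\[
T(F)\otimes_{\F[Y,Y']}\F[[Y,Y']]\ \simeq\ \bigl(\CFL(L)\otimes_\phi\mathcal R'\bigr)\otimes\Lambda
\]
over $\mathcal R'$. Here $\phi$ sends $(U,V,U',V')$ to $(\gamma X,V^p,\gamma'U',V')$ for units $\gamma,\gamma'\in\F[[Y,Y']]$. A generator of $\CFL(L)$ of Alexander bigrading $(s_1,s_2)$ has bigrading $(ps_1-\frac{p-1}2,s_2)$.
\end{theorem}

Passing to quotient complexes gives spectral sequences that need no completion. Their two ends have the same factor $\Lambda$ and no other auxiliary factor. For $s\in\Z$ write $s_j=\lfloor(s-\sigma_j)/p\rfloor$.

\begin{corollary}\label{cor:ss}
For $s\in\Z$, $0\le j<p$ and $m\ge1$ there are spectral sequences
\begin{align*}
\HFK^-(\wt K,ps+\sigma_j)\otimes\Lambda&\ \Longrightarrow\ \HFK^-(K,s)\otimes\Lambda,\\
H_*\bigl(\CFK(\wt K,s)/(UV)^{pm}\bigr)\otimes\Lambda&\ \Longrightarrow\ \bigoplus_{i=0}^{p-1}H_*\bigl(\CFK(K,s_i)/(UV)^m\bigr)\otimes\Lambda .
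\end{align*}
\end{corollary}

Each integer is uniquely of the form $ps+\sigma_j$, so the first family accounts for every Alexander grading of $\wt K$. It lifts Murasugi's congruence \cite{Mur} term by term, when that congruence is written as
\[
\frac{\Delta_{\wt K}(t)}{1-t^{-1}}\equiv\sum_{j=0}^{p-1}t^{\sigma_j}\frac{\Delta_K(t^p)}{1-t^{-p}}\pmod p .
\]

Let $\Hred(K,s)$ be the $\F[UV]$-torsion submodule of $H_*(\CFK(K,s))$.

\begin{corollary}\label{cor:ranks}
For $s\in\Z$ and $0\le j<p$,
\begin{align}
\dim\HFK^-(\wt K,ps+\sigma_j)&\ge\dim\HFK^-(K,s),\label{eq:minus}\\
\dim\Hred(\wt K,s)&\ge\sum_{i=0}^{p-1}\dim\Hred(K,s_i),\label{eq:red}\\
\sum_{i=0}^{p-1}\dim\widehat{\HFK}(\wt K,ps+\sigma_j+i)&\ge\dim\widehat{\HFK}(K,s).\label{eq:hat}
\end{align}
\end{corollary}

The case $p=2$, $j=0$ of \eqref{eq:hat} is Boyle's form \cite[Theorem 1]{Boy} of Hendricks's inequality. Inequality \eqref{eq:red} uses the whole complex and all $p$ summands of Theorem \ref{thm:knot} at once. It has the following consequence.

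\begin{corollary}\label{cor:surgery}
Let $\wt K$ have period $q=p^r$ and quotient $K$. For all sufficiently large $N$,
\[
\dim\mathit{HF}_{\mathrm{red}}(S^3_N(\wt K);\F_p)\ \ge\ q^2\,\dim\mathit{HF}_{\mathrm{red}}(S^3_N(K);\F_p).
\]
For no $q$ can $q^2$ be replaced by a larger constant. In particular, if $\wt K$ is an L-space knot over $\F_p$, then so is $K$.
\end{corollary}

Boyle \cite[Section 4]{Boy} showed that quotients of periodic L-space knots are L-space knots if the L-space conjecture holds. Lidman and Manolescu \cite{LM} proved Smith inequalities for unbranched covers of rational homology spheres. Those do not apply here, because the action on a surgery has fixed points.

The localization theorems of Seidel and Smith \cite{SS} and, at odd primes, of Bao, Lawson and Mak \cite{BLM} concern exact Lagrangians. Once every basepoint may be crossed, the Heegaard tori bound holomorphic disks. Our proof makes use of these disks. If every square of a grid diagram is given its own variable, the differential squares to an explicit nonzero function. We show that this function essentially determines the grid complex (Theorem \ref{thm:rigid}), and we recognize the Tate complex by computing the square of its differential. The combinatorics behind this rigidity is a version of the computation of the complex of positive domains by Manolescu and Sarkar \cite{MS}, which Tao \cite{Tao} extended to the full grid. Our equivariant Floer complex is a homotopy colimit, as in \cite{HLS}.

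Our methods give nothing when the characteristic does not divide the period. In particular we do not obtain Corollary \ref{cor:surgery} for periods that are not prime powers. We also do not determine the units $\gamma_j$, or show that the action on $F$ is independent of choices.

Section \ref{sec:HF} collects the Heegaard Floer theory that we use. Section \ref{sec:diagrams} describes our diagrams and deduces the corollaries. Section \ref{sec:tate} constructs the equivariant complexes, and Section \ref{sec:rigid} proves the rigidity theorem. Theorems \ref{thm:knot} and \ref{thm:link} are proved in Section \ref{sec:loc}. Section \ref{sec:examples} gives examples, including those showing that $q^2$ is optimal.

\section{Heegaard Floer complexes}\label{sec:HF}

In a multi-pointed Heegaard diagram $(\Sigma,\al,\be,\mathbf w,\mathbf z)$, each component of $\Sigma-\al$ or $\Sigma-\be$ contains one point of $\mathbf w$ and at most one point of $\mathbf z$. Points of $\mathbf w$ that do not lie on the link are called \emph{free}. A diagram, possibly with more than two attaching sets, is \emph{admissible} if every nonzero periodic domain missing $\mathbf w$ has multiplicities of both signs.

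Given \emph{weights} $t_q$ at finitely many points $q$ off the curves, we count a holomorphic polygon of domain $D$ with coefficient $t^D=\prod t_q^{n_q(D)}$. The \emph{standard weights} are as follows. Each point of $\mathbf w$ has its own variable, of Maslov degree $-2$. The points of $\mathbf z$ on one link component share one variable, of Maslov degree $0$. In the Alexander grading of a component, its $w$-variables have degree $-1$, its $z$-variable has degree $1$, and all other variables have degree $0$.

We use the following standard facts \cite{OS08,MO,Zem}. For odd $p$, signs are given by the canonical orientations of Abouzaid and Manolescu \cite{AM}, which come from the Lie group Pin structures on the tori; see also \cite[Sections 5--7]{AE}.

\begin{enumerate}
\item[(H1)] Only nonnegative domains contribute, and an empty embedded rectangle contributes $\pm1$. The polygon maps satisfy the $A_\infty$ relations in each homotopy class, except that boundary degenerations give
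\[
\partial^2=\sum_At^A-\sum_Bt^B .
\]
Here $A$ and $B$ run over the components of $\Sigma-\al$ and $\Sigma-\be$. We call this element the \emph{curvature}.

\item[(H2)] Suppose that $\be$ and $\be'$ differ by isotopies and handleslides missing the basepoints. With standard weights and in Alexander grading zero, the homology of $\mathit{CF}(\be,\be')$ is $\F$ in Maslov degree $0$ and vanishes in positive degrees. A product of generators is a generator. Multiplication by a generator is a homotopy equivalence $\mathit{CF}(\al,\be)\to\mathit{CF}(\al,\be')$. For small Hamiltonian translates, the last statement holds with any weights placed away from the isotopy. The same statements hold for $\al$.

\item[(H3)] Adding a pair of basepoints to a link component replaces a complex $C$, up to homotopy, by the cone of $U_{\rm new}-U_{\rm old}$ on $C[U_{\rm new}]$. Adding a free basepoint of weight $Z$, encircled by a new pair of curves, replaces $C$ by the cone of $Z-a$ on $C[Z]$. Here $a$ is the weight of the surrounding component of $\Sigma-\al$. The second operation preserves the Alexander gradings of generators.

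\item[(H4)] In a diagram for $K\cup J$, giving weight $1$ to the $z$-basepoints on $J$ yields a diagram for $K$ with free basepoints, and $A=A_1-\lambda/2$. Giving weight $1$ to the $w$-basepoints on $J$ instead yields $A=A_1+\lambda/2$.
\end{enumerate}

Recall also that $\mathit{CFK}^-(K)=\CFK(K)/V$ and that
\[
H_*(\CFK(K,s))\cong\F[UV]\oplus\Hred(K,s).
\]
The second summand is finite-dimensional and vanishes for $|s|\gg0$. The large surgery theorem \cite{OS04,Ras} says that for $N\gg0$
\begin{equation}\label{eq:rho}
\dim\mathit{HF}_{\mathrm{red}}(S^3_N(K))=\rho(K):=\sum_s\dim\Hred(K,s).
\end{equation}

\section{Periodic diagrams and proofs of the corollaries}\label{sec:diagrams}

\subsection{Heegaard diagrams for periodic knots}

Choose a toroidal grid diagram $\mathcal G$ for $L$, of size $n$, in which $J$ has just two pairs of basepoints. To find one, draw $J$ as a small rectangle, and let each strand of $K$ through its spanning disk pass under the left side and over the top side.

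Row $i$ and column $i$ are those containing $w_i$. We number the basepoints so that rows $1$ and $2$ contain $\{w_1,z_1\}$ and $\{w_2,z_2\}$, and columns $1$ and $2$ contain $\{w_1,z_2\}$ and $\{w_2,z_1\}$. These four points lie on $J$.

As in \cite{Lev}, lift $\mathcal G$ to the $p$-fold cover of the torus branched at these four points. The result is an admissible diagram $\wt{\mathcal G}$ for $\wt L$. Each curve has $p$ lifts. Rows and columns $1$ and $2$ lift to spheres with $2p$ holes, and every other row or column lifts to $p$ annuli. The $G$-invariant generators are the preimages $\wt x$ of grid states $x$.

\begin{lemma}\label{lem:gradings}
We have $A_1(\wt x)=pA_1(x)-\frac{p-1}2$ and $A_2(\wt x)=A_2(x)$.
\end{lemma}

\begin{proof}
We follow the Euler characteristic argument of \cite[Section 3.1]{Hen}. Lifting domains shows that $A_1(\wt x)=pA_1(x)+k_1$ and $A_2(\wt x)=A_2(x)+k_2$ for constants $k_1,k_2$. A domain of index $\mu$ with total multiplicity $b$ at the branch points lifts to one of index $p\mu-(p-1)b$. For odd $p$ this has the parity of $\mu$. Free orbits of generators contribute nothing modulo $p$, so the graded Euler characteristics satisfy
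\[
\chi_{\wt{\mathcal G}}(t_1,t_2)\equiv\pm t_1^{k_1}t_2^{k_2}\chi_{\mathcal G}(t_1^p,t_2)\pmod p .
\]
By \cite[Theorem 1.3]{OS08}, $\chi_{\mathcal G}$ is $\Delta_L$ times a monomial and powers of the $1-t_i^{-1}$. It is nonzero modulo $p$ because $\Delta_L(1,1)=\pm\lambda$. Up to sign, $\chi_{\mathcal G}$ is symmetric about $(-\frac{n-3}2,-\frac12)$ and $\chi_{\wt{\mathcal G}}$ is symmetric about $(-\frac{p(n-2)-1}2,-\frac12)$. Comparing the centers gives $k_1=-\frac{p-1}2$ and $k_2=0$.
\end{proof}

We also need certain stabilizations of $\wt{\mathcal G}$. An \emph{invariant pair} around a branch point is the preimage of a small $\alpha$-circle and a small $\beta$-circle that both encircle the point and meet twice. It consists of two $G$-invariant circles.

For $0\le j<p$, form $\mathcal D_j$ from $\wt{\mathcal G}$ by adding $j$ concentric invariant pairs around each of $z_1,z_2$, and $p-1-j$ around each of $w_1,w_2$. Put a free basepoint just inside each pair, and move the four axis basepoints to just outside the outermost pairs. We place each of these basepoints on an invariant circle, its \emph{marker}, which misses all the curves. Multiplicities at these basepoints are then $G$-invariant functions of a domain.

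The weights on $\mathcal D_j$ are the standard ones, named as follows.
\begin{itemize}
\item For $i\ge3$, the lifts of $w_i$ have weights $U_{i,l}$ $(l\in\Z/p)$, and the lifts of $z_i$ have weight $V$.
\item The points $w_1,w_2$ have weights $U_1',U_2'$, and $z_1,z_2$ have weight $V'$.
\item From the center outwards, the free basepoints around $z_1$ have weights $Z_0,\dots,Z_{j-1}$, and those around $w_1$ have weights $Z_{p-1},\dots,Z_{j+1}$.
\item The free basepoints around $z_2$ and $w_2$ have weights $Z_i^*$, indexed in the same way.
\end{itemize}
Put $X_i=\prod_lU_{i,l}$, $X=X_3$ and $U'=U_1'$. The $G$-invariant monomials in the weights of the link basepoints span the ring
\[
S=\F[X_3,\dots,X_n,V,U_1',U_2',V'].
\]
By (H3), the complex of $\mathcal D_j$ is quasi-isomorphic to $\CFL(\wt L)$, with every $U_{i,l}$ acting as $U$. Hence $X$ acts as $U^p$.

\subsection{Proofs of the corollaries}

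We assume Theorem \ref{thm:knot} for the rest of this section. The functor $T$ commutes with mapping cones.

\begin{proof}[Proof of Corollary \ref{cor:ss}]
Take the cone of $V$ on both sides of Theorem \ref{thm:knot}. Since $Y$ acts nilpotently on the homology of this cone, the completion has no effect. The left side is $T$ of a complex quasi-isomorphic to $\mathit{CFK}^-(\wt K)$. On the right $\mathcal R/V=\F[X]$, so the $j$th summand is $\mathit{CFK}^-(K)\otimes\Lambda$, with grading $s$ moved to $ps+\sigma_j$. The $\sigma_j$ are distinct modulo $p$. This gives the first spectral sequence.

For the second, take the cone of $Y^m$, which acts on $\CFK(\wt K)$ as $(UV)^{pm}$. The ring $\F[X,V]$ is free over $\F[X,V^p]$ on $1,V,\dots,V^{p-1}$. So in Alexander grading $s$, the $i$th summand on the right is the completion of $\CFK(K,s_i)\otimes\Lambda$, on which $Y$ is a unit times $UV$.
\end{proof}

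\begin{proof}[Proof of Corollary \ref{cor:ranks}]
The first spectral sequence gives \eqref{eq:minus}. For large $m$ the second gives
\[
pm+2\dim\Hred(\wt K,s)\ge\sum_i\bigl(m+2\dim\Hred(K,s_i)\bigr),
\]
which is \eqref{eq:red}. For \eqref{eq:hat}, take the cones of both $V$ and $X$. In grading $\wt s=ps+\sigma_j$, the complex $\mathit{CFK}^-(\wt K)/U^p$ is filtered with quotients $\widehat{\mathit{CFK}}(\wt K,\wt s+i)$ for $0\le i<p$. The right side becomes $\widehat{\mathit{CFK}}(K,s)\otimes\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surgery}]
For fixed $i$, the map $s\mapsto s_i$ is $p$-to-one onto $\Z$. Summing \eqref{eq:red} over $s$ therefore gives $\rho(\wt K)\ge p^2\rho(K)$ when $q=p$. In general, the quotient of $\wt K$ by the subgroup of order $p$ has period $p^{r-1}$, and we induct. Now apply \eqref{eq:rho}. A knot has a positive L-space surgery exactly when $\rho$ vanishes, and negative surgeries are handled by taking mirrors. Optimality is shown in Example \ref{ex:torus}.
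\end{proof}

\section{Equivariant Floer complexes}\label{sec:tate}

\subsection{The Tate construction}

Let $F$ be a $\Z$-graded complex of $\F[G]$-modules. Let $F^\uparrow$ be the space of series $\sum_{m\ge m_0}x_m$ with $x_m$ of degree $m$. Define $T(F)=F^\uparrow\oplus\epsilon F^\uparrow$, with $\epsilon$ odd and
\begin{equation}\label{eq:tate}
d(x+\epsilon x')=\partial x+(1+\tau+\dots+\tau^{p-1})x'+\epsilon\bigl((1-\tau)x-\partial x'\bigr).
\end{equation}
When $F$ has Alexander gradings, we do this in each of them separately. This is the usual complex for Tate hypercohomology, with the periodicity class set equal to $1$.

The functor $T$ is exact. It preserves quasi-isomorphisms, since a contraction of $F$ gives one of $T(F)$ by a geometric series in increasing degrees. If $H_*(F)$ is bounded above, the Tate spectral sequence starts from $H_*(F)\otimes\Lambda$ and converges to $H_*(T(F))$. Its differentials do not lower degree.

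Write $\Tr v=\sum_l\tau^lv$ and $\Nm v=\prod_l\tau^lv$. The Tate complex of an induced complex $C\otimes\F[G]$ is contractible. If $F$ is a module over a $G$-algebra, multiplication by a trace $\Tr v$ factors through an induced complex. So traces act as zero on $H_*(T(F))$.

Formula \eqref{eq:tate} makes sense when $\partial^2=\omega$ is a nonzero scalar and $\tau$ is any automorphism commuting with $\partial$. In that case
\begin{equation}\label{eq:curv}
d^2=\omega+1-\tau^p .
\end{equation}
We shall replace $\tau$ by $(1+v)\tau$, whose $p$th power is $\Nm(1+v)$, with $v$ given by the next lemma.

\begin{lemma}\label{lem:twist}
Let $B=\prod_{r\ge0}B_r$ be a commutative graded $G$-algebra over $\F$. Let $I=\prod_{r\ge1}I_r$ be an ideal such that each $I_r\subset B_r$ has a basis permuted by $G$, and let $I^{\rm fix}$ be the closed span of the fixed basis elements. Suppose that $\omega\in I^G$ and $v_1\in I_1$ satisfy $\omega_1-\Tr v_1\in I^{\rm fix}$. Then there is $v=v_1+v_2+\cdots\in I$ with
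\[
\omega':=\omega+1-\Nm(1+v)\in I^{\rm fix}.
\]
Moreover $\omega'\equiv\omega-\Nm v$ modulo traces.
\end{lemma}

\begin{proof}
The degree $r$ part of $\omega'$ is $-\Tr v_r$ plus an element of $I_r^G$ determined by $v_1,\dots,v_{r-1}$. Since $I^G=I^{\rm fix}+\Tr I$, we can choose the $v_r$ inductively. The last claim holds because $\Nm$ is additive modulo traces, $p$ being prime.
\end{proof}

We also need Gaussian elimination in the presence of curvature.

\begin{lemma}\label{lem:cancel}
Let $d$ be an odd endomorphism of a $\Z/2$-graded module $M\oplus P\oplus Q$ over a commutative ring, and let $d^2=\omega$ be a scalar. Suppose that the component $P\to Q$ of $d$ is bijective. Then $M$ has an odd endomorphism $\delta$ with $\delta^2=\omega$, and there is a homotopy equivalence $\iota\colon(M,\delta)\to(M\oplus P\oplus Q,d)$ with $\iota(m)-m\in P+dP$. Both $\delta$ and $\iota$ respect every grading respected by $d$ and the decomposition.
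\end{lemma}

\begin{proof}
The submodule $P\oplus dP$ is preserved by $d$ and is complementary to $M$. It is contracted by the map $h$ with $h|_P=0$ and $h(dx)=x$ for $x\in P$. Let $\delta$ be induced on the quotient. Extend $h$ by zero on $M$. Then $dh+hd$ is a retraction onto $P\oplus dP$ that commutes with $d$, and we take $\iota=1-dh-hd$.
\end{proof}

\subsection{The equivariant complex}

Let $(\Sigma,\al,\be)$ be an admissible $G$-invariant diagram with $G$-equivariant weights, such as $\mathcal D_j$. Let $\mathcal I=G\times\mathbb N$, ordered by $(g,m)<(g',m')$ if $m<m'$. This is a directed poset on which $G$ acts freely.

For $i\in\mathcal I$ choose generic small Hamiltonian translates $\al_i,\be_i$ with $g\al_i=\al_{gi}$ and $g\be_i=\be_{gi}$. We arrange that any two translates of one curve meet in two points; small sinusoidal graphs in equivariant annular coordinates will do. The group $G$ acts freely on tuples of labels. So we may choose Pin structures and generic almost complex structures for polygons on one tuple in each orbit, and transport them by $G$. Then $G$ commutes with all polygon maps.

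For $i<i'$, let $\Theta_{ii'}$ be the top generator for the pair of $\beta$-translates, scaled $G$-invariantly. These are cycles. By degree, the only polygons among them that contribute to $\mu^k(\Theta,\dots,\Theta)$ miss all weighted points, and the product vanishes for $k\ge3$. For $k=2$ the product is a nonzero multiple of $\Theta$. The multiples form an invariant $2$-cocycle on the contractible nerve of $\mathcal I$. Since $H^k(G;\F^\times)=0$ for $k>0$, we may rescale so that $\Theta_{ii'}\Theta_{i'i''}=\Theta_{ii''}$. Do the same for $\al$.

The \emph{equivariant complex} is the homotopy colimit
\[
F=\bigoplus_{i_0<\dots<i_a,\ \ k_0<\dots<k_b}\mathit{CF}(\al_{i_0},\be_{k_0})[a+b].
\]
Its differential is the bar differential, a signed sum of two kinds of terms. Terms of the first kind omit a label other than $i_0$ and $k_0$. Terms of the second kind apply the polygon map with $\Theta$'s along initial segments $i_0,\dots,i_{a'}$ and $k_0,\dots,k_{b'}$, and discard the labels before $i_{a'}$ and $k_{b'}$.

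The group $G$ acts on $F$. By (H1), $\partial^2$ is the curvature of the original diagram. Each basis element lies near a generator of the original diagram. Each term of $\partial$ has weight $t^D$ for a nonnegative domain $D$ between the corresponding generators.

If the curvature vanishes, the inclusion of any one $\mathit{CF}(\al_i,\be_k)$ in $F$ is a quasi-isomorphism. Indeed, filtering by $a+b$ gives the derived colimit of the Floer homology groups over the directed poset $\mathcal I\times\mathcal I$, and the transition maps are isomorphisms by (H2).

\begin{lemma}\label{lem:slide}
Suppose that two admissible invariant diagrams have the same basepoints, markers and standard weights, and differ by isotopies and handleslides missing these. Then their equivariant complexes are related by a zigzag of $G$-equivariant quasi-isomorphisms, linear over all the variables.
\end{lemma}

\begin{proof}
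The intermediate moves need not be equivariant. Suppose first that the four attaching sets form an admissible diagram. Replace $\mathcal I$ by $\mathcal I\times\{0,1\}$, again ordered by the $\mathbb N$-coordinate. Use translates of the first diagram over $0$ and of the second over $1$.

We extend the given $\Theta$'s to a $G$-invariant $A_\infty$-functor on this poset. This means an element $\Theta_{i_0\cdots i_a}$, of Maslov degree $a-1$ and Alexander grading zero, for each chain. Its boundary must be the usual signed sum of the elements with one interior label omitted and of the polygon products of elements belonging to consecutive subchains. On the two copies of $\mathcal I$ we take the given elements for $a=1$ and zero for $a>1$.

For the other chains we induct on $a$, choosing on one chain in each orbit. For $a=1$ take generators as in (H2). Since $H^1(G;\F^\times)=H^2(G;\F^\times)=0$, the new generators can be scaled so that all products agree on homology. This settles $a=2$. For $a\ge3$ the required boundary is a cycle of positive degree, so it is a boundary by (H2).

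The homotopy colimit over the larger poset contains both equivariant complexes. Both inclusions are quasi-isomorphisms, by the argument preceding the lemma.

In general, work in the quotient surface cut along the markers. Winding \cite[Section 9]{JTZ} produces a third pair of attaching sets, isotopic to the first, that forms an admissible diagram with each of the two given pairs. Admissibility lifts to the cover, because a nonnegative periodic domain pushes forward to a nonnegative periodic domain. Now apply the first case twice.
\end{proof}

Let $F_j$ be the equivariant complex of $\mathcal D_j$. It is quasi-isomorphic to $\CFL(\wt L)$. In particular $H_*(F_j)$ is finitely generated over $\F[X,V,U',V']$. By the Tate spectral sequence, so is $H_*(T(F_j))$.

Let $F_j^K=F_j/(V'-1)$, which is quasi-isomorphic to $\CFK(\wt K)$. On $F_j^K$ we write $Z_j$ for $U_1'$. Setting $V'=1$ identifies the summand of $F_j$ in any sufficiently large $A_2$-grading with $F_j^K$, and under this identification $Y'$ becomes $Z_j$.

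\subsection{Three relations}

\begin{lemma}\label{lem:relations}
On the homology of $T(F_j)$,
\begin{enumerate}
\item[(i)] $U_1'=U_2'$;
\item[(ii)] $X_iV^p=(Y')^p-Y'$ for every $i\ge3$.
\end{enumerate}
On the homology of $T(F_j^K)$ there are constants $\kappa,\kappa'\in\F^\times$ such that
\begin{enumerate}
\item[(iii)] $Z_{i+1}-Z_i=\kappa$ for $i\ge j$, and $Z_{i+1}-Z_i=\kappa'$ for $i<j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a deformation $d+\xi h$ over $\F[\xi]/(\xi^2)$ has square $\xi f$, then $f=dh+hd$. We find such a deformation in each case.

(i) Give $z_1$ the weight $V'+\xi$. The curvature is $\xi(U_1'-U_2')$.

(ii) Adjoin variables $\xi_l$ $(l\in\Z/p)$, permuted by $G$, with $\xi_l^2=0$, and put $\xi=\prod_l\xi_l$. Choose a point in the square where row $1$ meets column $i$. Give its lift in the column of weight $U_{i,l}V$ the weight $1+\xi_l$. The curvature is
\[
\omega=Y'\bigl(\Nm(1+\xi_0)-1\bigr)-\Tr(\xi_0U_{i,0}V).
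\]
Apply Lemma \ref{lem:twist} to the ring generated by the $\xi_l$ and the link weights, graded by degree in the $\xi_l$. Take $I$ to be the ideal generated by the $\xi_l$, with its monomial basis, and take $v_1=\xi_0(Y'-U_{i,0}V)$. Then $I^{\rm fix}=\xi S$, which contains no nonzero trace. Modulo traces, $\omega\equiv\xi Y'$ and $\Nm v\equiv\Nm v_1$. Therefore
\[
\omega'=\xi\bigl(Y'-(Y')^p+X_iV^p\bigr).
\]
By \eqref{eq:curv}, the Tate construction formed with $(1+v)\tau$ has $d^2=\omega'$.

The monomials in the $\xi_l$ other than $1$ and $\xi$ lie in free orbits and are killed by $\xi$. They span a subquotient with a finite filtration by Tate complexes of induced complexes, which are acyclic. Cancel this subquotient by Lemma \ref{lem:cancel}. What remains is a deformation of $T(F_j)$ over $\F[\xi]/(\xi^2)$ with square $\omega'$.

(iii) Let $c$ be one of the invariant $\beta$-circles. All its translates lie in a thin annulus with an angle coordinate in $\mathbb R/\Z$. The rotation $\tau$ adds $m/p$ to this coordinate, where $m$ is prime to $p$ and depends only on the branch point encircled.

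Each basis element of $F_j^K$ has one coordinate on a translate of $c$. The boundary of each polygon counted by $\partial$ gives a path in the annulus from the input coordinate to the output coordinate. Lifting angles and paths to $\mathbb R$ defines a free module over $\F[t^{\pm1}]$, where $t$ is the deck transformation, together with a lift of $\partial$. The rotation lifts too, and the lift satisfies $\tau^p=t^m$.

Polygons among the $\Theta$'s miss the basepoints on both sides of the annulus, so their boundaries do not wind around it. Thus the $A_\infty$ relations persist. The two $\beta$-degenerations adjacent to $c$ wind once, in opposite directions. If their weights are $Z_{\rm in}$ and $Z_{\rm out}$, the curvature is therefore $(1-t)Z_{\rm in}+(1-t^{-1})Z_{\rm out}$, for a suitable direction of the angle coordinate. Put $t=1+\xi$ with $\xi^2=0$. Then \eqref{eq:curv} gives
\[
d^2=-\xi(Z_{\rm in}-Z_{\rm out}+m).
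\]
Apply this to the circles around $w_1$ and $z_1$. For the outermost circle around $z_1$ we have $Z_{\rm out}=U_2'$, which equals $Z_j$ on homology by (i).
\end{proof}

\section{Rigidity of the grid complex}\label{sec:rigid}

Let $R=\F[[t_q]]$, with one variable for each square $q$ of $\mathcal G$. Let $a_i$ and $b_i$ be the weights of row $i$ and column $i$. By (H1), the Floer complex $C$ of $\mathcal G$ over $R$ has curvature $\sum(a_i-b_i)$.

Let $c_1,\dots,c_n$ be power series in the $a_i$ and $b_i$ with nonzero constant terms. Let $C_c$ be obtained from $C$ by multiplying the variable of the square containing $w_i$ by $c_i$. Its curvature is $\sum c_i(a_i-b_i)$.

Consider free $R$-modules of the form $\bigoplus_x\Lambda_x\otimes R$, where $x$ runs over grid states. A map between two such modules is \emph{supported on domains} if its $(x,y)$ entry is a series $\sum f_Dt^D$ over nonnegative domains $D$ from $x$ to $y$.

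\begin{theorem}\label{thm:rigid}
Let $M=\bigoplus_x\Lambda_x\otimes R$, where each $\Lambda_x$ is a copy of $\Lambda$. Let $\delta$ be an odd endomorphism of $M$, supported on nonzero domains, with $\delta^2=\sum c_i(a_i-b_i)$. Then there are an odd square-zero endomorphism $\eta$ of $\Lambda[[a_1]]$ and an isomorphism, supported on domains,
\[
(M,\delta)\cong C_c\otimes_{\F[[a_1]]}(\Lambda[[a_1]],\eta).
\]
\end{theorem}

Let $E$ be the space of maps $M\to C_c$ supported on domains. The curvatures of $M$ and $C_c$ agree, so $E$ is a complex. It is a product of copies of $\Lambda_x^*$, one for each nonnegative domain starting at $x$. As a module, $E=\overline E[[a_1]]$, where $\overline E=E/a_1E$ corresponds to the domains that vanish somewhere in row $1$.

\begin{lemma}\label{lem:domains}
There is a state $x_0$ such that the projection $\overline E\to\Lambda_{x_0}^*$, onto the factor of the zero domain at $x_0$, is a quasi-isomorphism. The target has zero differential.
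\end{lemma}

\begin{proof}
The differential strictly enlarges domains, so the projection is a chain map for any $x_0$. We show that its kernel is acyclic, using a sequence of complete filtrations.

First filter by total multiplicity in row $1$. The graded pieces split according to the vector of multiplicities in that row. For each such vector choose a square where it vanishes. Give the squares coordinates $(k,l)$ with $0\le k,l<n$, so that the chosen square is $(0,0)$ and row $1$ is the strip $l=0$.

A state is now a permutation $x$ of $\{1,\dots,n\}$. Put $r_x(k,l)=\#\{k'\le k:x(k')\le l\}$. Let $x_0$ be the order-reversing permutation, in the coordinates chosen for the zero vector. The domains from $x$ to $y$ that vanish at $(0,0)$ are
\[
D(k,l)=r_x(k,l)-r_y(k,l)+f(k)+g(l),\qquad f(0)=g(0)=0.
\]
The functions $f$ and $g$ are the multiplicities along $l=0$ and $k=0$, so they are nonnegative when $D$ is.

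Next filter by total multiplicity along $k=0$. The pieces now have fixed $f$ and $g$, and are finite-dimensional. Precomposition with a nonzero domain missing both strips increases $\sum_{k,l}r_x(k,l)$. So after filtering by this sum we may also fix $x$. The remaining complex is indexed by the states $y$ for which $D\ge0$, and its differential is postcomposition with the differential of $C_c$.

Suppose $f\ne0$, and choose $k\ge1$ with $f(k)>f(k-1)$. For every $y$ and $l$,
\[
D(k,l)-D(k-1,l)=f(k)-f(k-1)+[x(k)\le l]-[y(k)\le l]\ge0 .
\]
So nonnegativity of $D$ on the vertical strip $k$ follows from nonnegativity on the other vertical strips. The same conclusion holds if $f=g=0$ and $x(k)<x(k+1)$. In that case $D(k,l)\ge D(k-1,l)$ for $l\ge x(k)$, and $D(k,l)\ge D(k+1,l)$ for $l<x(k)$, where $D(n,l)=0$.

Exchanging $y(k)$ and $y(k+1)$ changes $D$ only on strip $k$. In both cases, therefore, this exchange preserves the index set. Filter by total multiplicity outside strip $k$. The only surviving terms of the differential are the rectangles in strip $k$ that miss $l=0$. They pair off the states $y$ under the exchange, with nonzero coefficients. So the piece is acyclic. The case $g\ne0$ is symmetric.

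There remains the case $f=g=0$ and $x=x_0$. Since $r_{x_0}\le r_y$ for every $y$, the only nonnegative domain is then the zero domain at $x_0$. This factor is not in the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Write the kernel in Lemma \ref{lem:domains} as $P\oplus Q$, with the differential mapping $P$ isomorphically onto $Q$. The component $P[[a_1]]\to Q[[a_1]]$ of the differential of $E$ is then bijective. Lemma \ref{lem:cancel} gives a differential on $\Lambda_{x_0}^*[[a_1]]$, divisible by $a_1$, and an $\F[[a_1]]$-linear chain map from this complex to $E$. Modulo $a_1$, this map is a section of the projection.

Let $\eta$ be the dual differential on $\Lambda_{x_0}[[a_1]]$. By adjunction we obtain a map
\[
\Phi\colon M\to C_c\otimes_{\F[[a_1]]}(\Lambda_{x_0}[[a_1]],\eta)
\]
that commutes with the differentials and is supported on domains. Let $\Phi_x\colon\Lambda_x\to\Lambda_{x_0}$ be its coefficient at the zero domain at $x$. Then $\Phi_{x_0}$ is the identity.

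Let $r$ be a rectangle of width one from $x$ to $y$. It is not a composite of two nonzero nonnegative domains. Comparing coefficients of $t^r$ shows that $\Phi_y\delta_r$ is a nonzero multiple of $\Phi_x$, up to a sign depending on parity. Hence $\Phi_y$ is onto whenever $\Phi_x$ is. Every state can be reached from $x_0$ by such rectangles. So every $\Phi_x$ is onto, and therefore bijective. Since $R$ is complete, $\Phi$ is an isomorphism.
\end{proof}

\section{Proofs of the localization theorems}\label{sec:loc}

\subsection{The link Floer complex}

\begin{proposition}\label{prop:link}
For each $j$, the complex $F_j$ satisfies the conclusion of Theorem \ref{thm:link}.
\end{proposition}

\begin{proof}
\emph{Step 1: a variable for every region.} Give each region of $\wt{\mathcal G}$ its own variable. For the four regions containing branch points, place the variable on the marker of the axis basepoint. Keep the weights $Z_i,Z_i^*$. The group $G$ permutes the new variables. We identify $R$ with the completed span of the invariant monomials, by sending $t_q$ to the weight of the preimage of the square $q$.

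Let $\overline F$ be the equivariant complex of $\mathcal D_j$ with all the new variables set to zero. It splits as $\bigoplus_{\mathbf x}\overline F_{\mathbf x}$ over the generators $\mathbf x$ of $\wt{\mathcal G}$. Each summand is quasi-isomorphic to the complex of the concentric pairs alone, with the outer regions blocked. By (H3) this is a Koszul complex on a full set of linear coordinates in the $Z_i,Z_i^*$. Hence $H_*(\overline F_{\mathbf x})=\F$.

With the new variables restored, the curvature is $\omega=\sum_{\wt w}(a_{\wt w}-b_{\wt w})$. The sum is over the lifts $\wt w$ of the $w_i$, and $a_{\wt w},b_{\wt w}$ are the weights of the lifted row and column containing $\wt w$.

Apply Lemma \ref{lem:twist} to power series in independent symbols $a_{\wt w},b_{\wt w}$, with $I$ generated by the differences $a_{\wt w}-b_{\wt w}$. A permuted basis of $I$ consists of the elements $m-\overline m$, where $m$ is a monomial involving some $b$, and $\overline m$ results from replacing each $b$ by the corresponding $a$. Then $I^{\rm fix}$ is the ideal of $\F[[a_i,b_i]]$ generated by the $a_i-b_i$.

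Take $v_1=\sum(a_{\wt w}-b_{\wt w})$, summed over one lift of each $w_i$ with $i\ge3$. Since $\omega'\equiv\omega-\Nm v$ modulo traces, the linear part of $\omega'$ in the $a_i,b_i$ is $\sum_{i\le2}(a_i-b_i)-\sum_{i\ge3}(a_i-b_i)$. Thus
\[
\omega'=\sum_ic_i(a_i-b_i)
\]
for power series $c_i$ with constant terms $\pm1$.

Consider pairs $(\mathbf x,m)$, where $m$ is a monomial in the new variables. Let $\mathbf T$ be the product, over the $G$-orbits $\mathcal O$ of such pairs, of the spaces $T\bigl(\bigoplus_{(\mathbf x,m)\in\mathcal O}\overline F_{\mathbf x}\,m\bigr)$. Give it the differential \eqref{eq:tate} formed with $(1+v)\tau$, so that $d^2=\omega'$.

The part $d_0$ of $d$ that does not raise the degree of $m$ is the Tate differential of each factor. A free orbit gives an induced complex, so its factor is $d_0$-acyclic. A fixed pair has the form $(\wt x,m)$ with $m\in R$, and its factor has $d_0$-homology $\Lambda$.

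Split each factor as a space of cycles representing its homology, plus $P$, plus $Q=d_0P$. We can do this $R$-linearly, by choosing the splitting when $m$ has no nontrivial invariant divisor. By completeness, the component $P\to Q$ of $d$ is bijective. Lemma \ref{lem:cancel} now gives
\[
\iota\colon(M,\delta)\to\mathbf T,\qquad M=\bigoplus_x\Lambda_x\otimes R,\qquad\delta^2=\omega'.
\]

Call $(\mathbf x,m)$ and $(\mathbf y,m')$ equivalent if $m'/m=t^D$ for a domain $D$ from $\mathbf x$ to $\mathbf y$, with multiplicities of any sign. Rows and columns are domains from any generator to itself. So $d$ preserves the $G$-orbit of the equivalence class, and hence so do $\delta$ and $\iota$. The class of $(\wt x,1)$ is fixed by $G$. Therefore $\iota(\Lambda_x)$ involves only pairs $(\mathbf y,t^D)$ with $D$ a domain from $\wt x$ to $\mathbf y$.

An invariant domain from $\wt x$ to $\wt y$ is the preimage of a domain from $x$ to $y$. Thus $\delta$ is supported on domains, and these are nonzero because $d_0$ vanishes on $M$. Theorem \ref{thm:rigid} gives
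\begin{equation}\label{eq:M}
M\cong C_c\otimes_{\F[[a_1]]}(\Lambda[[a_1]],\eta).
\end{equation}

\emph{Step 2: specialization.} Now send the variable of each region to the standard weight of the link basepoint it contains, or to $1$ if there is none. Then $a_{\wt w}-b_{\wt w}$ goes to zero, and so does $v$.

For a domain $D$ of $\wt{\mathcal G}$, let $|D|$ be the sum of the multiplicities of its pushforward to $\mathcal G$. A periodic domain pushes forward to a combination of rows and columns. Hence $|D|$ is determined by the endpoints of $D$ and the specialization of $t^D$. This has two consequences. First, only finitely many nonnegative domains have given endpoints and given specialized weight, so $\delta$, $\iota$ and \eqref{eq:M} can all be specialized. Second, measuring from an invariant base generator, $|D|$ defines a $G$-invariant filtration on the specialized complexes.

Let $\widehat S$ be the completion of $S$, in each Alexander bigrading, with respect to the $X_i$ and $U_i'$. Let $\widehat T$ be the completion of $T(F_j)$, in each bigrading, with respect to the degree in the $U_{i,l}$ and $U_i'$. We obtain an $\widehat S$-linear chain map from the specialization of $M$ to $\widehat T$. The filtration is complete on both.

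On the associated graded of $\widehat T$ the differential is $d_0$. Its homology is one copy of $\Lambda$ for each pair consisting of an invariant generator and an invariant monomial. Our map is the inclusion of exactly these classes. It is therefore a quasi-isomorphism.

We claim that $T(F_j)\otimes_S\widehat S\to\widehat T$ is also a quasi-isomorphism. For each $i\ge3$, take the elementary symmetric functions of the $U_{i,l}$. Together with $U_1'$ and $U_2'$, they form an invariant regular sequence on $F_j$ that defines the same completion. Since $T$ is exact, $\widehat T$ is the derived completion of $T(F_j)$ along this sequence. The homology of $T(F_j)$ is finitely generated over $S$, so derived completion induces ordinary completion on homology. The top symmetric function is $X_i$. The others are traces and act as zero. This proves the claim.

By Lemma \ref{lem:relations}(i) and (ii), it also suffices to complete at $Y$ and $Y'$. Hence $T(F_j)\otimes_{\F[Y,Y']}\F[[Y,Y']]$ is quasi-isomorphic over $\mathcal R'$ to the specialization of \eqref{eq:M}.

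\emph{Step 3: the grid factor.} The specialization of $C_c$ is the grid complex of $L$ with standard weights, after the following substitution. The weight of $w_i$ becomes $c_iU_i'$ for $i\le2$ and $c_iX_i$ for $i\ge3$, and the weight of the $z$-basepoints on $K$ becomes $V^p$. The $c_i$ are now units in the power series ring on the $X_iV^p$ and $U_i'V'$.

By (H3), this complex is quasi-isomorphic to the extension of $\CFL(L)$ to the ring
\[
\widehat S/(c_2U_2'-c_1U_1',\ c_4X_4-c_3X_3,\ \dots,\ c_nX_n-c_3X_3).
\]
The formal implicit function theorem identifies this ring with $\mathcal R'$. So the specialization of $C_c$ is quasi-isomorphic to $\CFL(L)\otimes_\phi\mathcal R'$, where $\gamma$ and $\gamma'$ are the images of $c_3$ and $c_1$. The gradings are given by Lemma \ref{lem:gradings}.

\emph{Step 4: $\eta=0$.} Work in a bigrading with both coordinates large. There $H_*(F_j)=\F[Y']$, generated in its top degree, and $G$ acts trivially on it. The Tate spectral sequence is $\F[Y']$-linear and its differentials do not lower degree, so it collapses. By Lemma \ref{lem:relations}(ii), the completed homology is $\F[[Y']]\otimes\Lambda$.

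The element $a_1$ specializes to $Y'$. If $\eta$ were nonzero, $(\Lambda[[a_1]],\eta)$ would be the cone of a nonzero power series in $a_1$. The homology of the specialization of \eqref{eq:M} would then be $\F[[Y']]$-torsion, a contradiction. So $\eta=0$, and the proposition follows.
\end{proof}

This proves Theorem \ref{thm:link}.

\subsection{The knot Floer complex}

Write $T_j=T(F_j^K)$. This is a complex over $\mathcal P=\F[X,V,Z_0,\dots,Z_{p-1}]$. For a complex $T'$ over $\mathcal P$, put
\[
T'\langle j\rangle=T'\otimes_{\F[Y,Z_j]}\F[[Y,Z_j]].
\]

Restrict Proposition \ref{prop:link} to a large $A_2$-grading. By (H3) and (H4), $\CFL(L)/(V'-1)$ is the cone of $U'-UV$ on $\CFK(K)[U']$. After applying $\phi$, the relation $\gamma'Z_j=\gamma Y$ eliminates $Z_j$. Thus
\begin{equation}\label{eq:one}
T_j\langle j\rangle\simeq\bigl(\CFK(K)\otimes_{\phi_j}\mathcal R\bigr)\otimes\Lambda
\end{equation}
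with $\phi_j$ of the required form. By (H4), a generator of Alexander grading $s$ lies in grading
\[
p\Bigl(s+\frac\lambda2\Bigr)-\frac{p-1}2-\frac\lambda2=ps+\sigma_0 .
\]

It remains to find all $p$ of the complexes \eqref{eq:one} inside the single complex $T_0$.

\begin{lemma}\label{lem:shift}
For $0\le j<p-1$, there is a zigzag of $\mathcal P$-linear quasi-isomorphisms between $T_j[Z_j^{-1}]$ and $T_{j+1}[Z_j^{-1}]$. It matches Alexander grading $s$ in the second with $s-\lambda$ in the first.
\end{lemma}

\begin{proof}
Let $N$ be the equivariant complex of $\mathcal D_j$ with separate weights $V_1',V_2'$ at $z_1,z_2$. Put $u=U_1'-U_2'$ and $v=V_1'-V_2'$. The curvature of $N$ is $uv$, and $N/v=F_j$.

We use the following instance of Kn\"orrer periodicity \cite{Kn}. The complex $N/uv$ is acyclic: if $\partial x=uvy$, then $uvx=uv\,\partial y$, so $x=\partial y$. The exact sequence
\[
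0\to N/u\xrightarrow{\ v\ }N/uv\to N/v\to0
\]
therefore gives an equivariant zigzag between $N/v$ and $N/u$. It is linear over all the variables and preserves $A_1$. It shifts $A_2$ and the Maslov grading by constants.

Let $\mathcal D_j'$ be the diagram $\mathcal D_j$ with $w_1,w_2$ forgotten and $z_1,z_2$ regarded as free basepoints of weights $Z_j,Z_j^*$. The summand of $N/v$ in a very positive $A_2$-grading is $F_j^K$. The summand of $N/u$ in a very negative $A_2$-grading is the equivariant complex of $\mathcal D_j'$, as one sees by setting $U_1'=U_2'=1$. In both identifications, $U_1'V_1'$ becomes $Z_j$.

Powers of $U_1'$ and $V_1'$ give equivariant maps in both directions between any two $A_2$-summands. Their composites are powers of $U_1'V_1'$. So after applying $T$ and then inverting $Z_j$, all the $A_2$-summands become isomorphic. This identifies $T_j[Z_j^{-1}]$ with the localized Tate complex of $\mathcal D_j'$. By (H4), grading $s$ in the latter corresponds to $s-\lambda$ in the former.

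Finally, $\mathcal D_j'$ and $\mathcal D_{j+1}$ have the same weighted basepoints, once $Z_{j+1},Z_{j+1}^*$ are renamed $U_1',U_2'$. They differ by handleslides. Indeed, the lift of row $1$ is a planar surface. Sliding the outermost $\alpha$-circle around $w_1$ over all $2p$ of its boundary curves produces a circle enclosing the marker of $z_1$. Do the same in row $2$, and likewise for the outermost $\beta$-circles in columns $1$ and $2$. The result is $\mathcal D_{j+1}$, and Lemma \ref{lem:slide} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knot}]
Take $F=F_0^K$. In each Alexander grading, the homology of $T_0$ is finitely generated over $\F[Y]$. By Lemma \ref{lem:relations}, on this homology
\[
Z_j=Z_0+j\kappa\qquad\text{and}\qquad Y=Z_0^p-Z_0=Z_0Z_1\cdots Z_{p-1}.
\]
By the Chinese remainder theorem, the natural map
\[
T_0\otimes_{\F[Y]}\F[[Y]]\longrightarrow\bigoplus_{j=0}^{p-1}T_0\langle j\rangle
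\]
is a quasi-isomorphism.

Fix $j$. On the homology of $T_0$, and on that of $T_j$, Lemma \ref{lem:relations}(iii) shows that $Z_i-Z_j$ is a nonzero constant for $i\ne j$. Hence $Z_0,\dots,Z_{j-1}$ act invertibly on the homology of both $T_0\langle j\rangle$ and $T_j\langle j\rangle$. Localization and completion are flat, so $j$ applications of Lemma \ref{lem:shift} give $T_0\langle j\rangle\simeq T_j\langle j\rangle$, with Alexander gradings lowered by $j\lambda$ on the left. Now apply \eqref{eq:one}, and note that $\sigma_0-j\lambda=\sigma_j$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
The right-handed trefoil has period $2$, with unknotted quotient and $\lambda=3$. So $\sigma_0=1$ and $\sigma_1=-2$. The two copies of $\HFK^-$ of the unknot occupy gradings $1,-1,-3,\dots$ and $-2,-4,\dots$ respectively. The group $\HFK^-$ of the trefoil is one-dimensional in exactly these gradings and is zero in all others. Thus every inequality \eqref{eq:minus} is an equality, and both summands of Theorem \ref{thm:knot} are needed to account for the whole group.
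\end{example}

\begin{example}\label{ex:torus}
Let $K$ be a positive L-space knot. By \cite{OS05}, $\CFK(K)$ is a staircase complex. That is, it is a free resolution of a monomial ideal $\mathfrak a\subset\F[U,V]$, whose colength is $\frac12\Delta_K''(1)$. The complex of the mirror $-K$ is the dual complex. Its torsion is $\operatorname{Ext}^2(\F[U,V]/\mathfrak a,\F[U,V])$, which has the same length. For torus knots this gives
\[
\rho(-T_{a,b})=\frac{(a^2-1)(b^2-1)}{24}.
\]
If $a$ is prime to $qb$, then $-T_{a,qb}$ has period $q$ and quotient $-T_{a,b}$. For $a,b\ge2$,
\[
\frac{\rho(-T_{a,qb})}{\rho(-T_{a,b})}=\frac{q^2b^2-1}{b^2-1},
\]
and this tends to $q^2$ as $b\to\infty$. So the constant in Corollary \ref{cor:surgery} is optimal for every $q$.
\end{example}

\begin{example}
Equality can also occur with $\rho(K)>0$. Let $K$ be the left-handed trefoil. Then $\wt K=K\#K$ has period $2$, with quotient $K$ and $\lambda=1$, so $\sigma_0=0$ and $\sigma_1=-1$. The group $\Hred(K,s)$ is $\F$ for $s=0$ and vanishes otherwise. The right side of \eqref{eq:red} is therefore $1,2,1$ for $s=-1,0,1$, and zero for all other $s$.

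The complex of $\wt K$ is the sum of the complex of $-T_{2,5}$ and one square centered in Alexander grading zero. These contribute $1,1,1$ and $0,1,0$ to the left side. Hence \eqref{eq:red} is an equality for every $s$, and $\rho(\wt K)=4\rho(K)$.
\end{example}

\end{document}
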